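# Continuity of the Ising phase transition under weak perturbations of arbitrary sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an Ising ferromagnet on $\mathbb Z^d$ with a summable, irreducible pair interaction $J$. Add a small, exponentially decaying, translation-invariant interaction $V$ that is unchanged when all spins are reversed. The terms of $V$ may have either sign and may involve any number of spins. We prove that, in every dimension and at every temperature, each periodic Gibbs measure is a mixture of two measures $\mu^+$ and $\mu^-$, and there is no latent heat. For $d\ge3$ we prove that the spontaneous magnetization is jointly continuous in the temperature and in $V$. In particular, the transition of the three-dimensional Ising model stays continuous under all such perturbations. For $d\ge3$ the total spin in a finite set $\Lambda$ satisfies

$$\operatorname{Var}_{\mu^+}(S_\Lambda)\le C|\Lambda|^{3/2+1/d},$$

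uniformly through the transition. The proofs use neither reflection positivity nor monotonicity. They rest on a general theorem: a Lee–Yang property that survives a slight weakening of the pair couplings allows at most two phases.

## 1 Introduction

Liu, Shao, Xie and Xu [14] proved optimal normal approximation bounds for the total spin of subcritical Ising ferromagnets with summable interactions. Their theorems stop short of the critical point, and their proofs need ferromagnetic pair couplings.

We study the total spin with both restrictions removed. The first question is then which values its density can take, and whether these values change continuously at the transition. Universality predicts that a weak perturbation respecting the spin-flip symmetry cannot change the order of the transition. We prove this prediction for $d\ge3$.

### 1.1 Model and notation

Let $J:\mathbb Z^d\to[0,\infty)$ be symmetric, with $J(0)=0$ and $\|J\|_1=\sum_xJ(x)<\infty$. We assume that $J$ is irreducible, meaning that its support generates $\mathbb Z^d$. Fix a finite symmetric generating set $D$ in the support, and put $j=\min_{z\in D}J(z)$. Two sites are *adjacent* if their difference lies in $D$. Connectedness refers to this adjacency.

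A function of the spins is *even* if it is invariant under $\sigma\mapsto-\sigma$. A *perturbation* is a translation-invariant family $V=(V_X)$, indexed by finite connected sets, in which $V_X$ is a real even function of $(\sigma_x)_{x\in X}$. Set

$$\beta_0=\frac1{4\|J\|_1},\qquad \kappa=\frac{\beta_0j}2,\qquad A=\frac{16}{(1-e^{-2\kappa})^2},\tag{1.1}$$

and

$$\|V\|=\sum_{X\ni0}A^{|X|}\|V_X\|_\infty,\qquad \mathcal B=\{V:\|V\|<\|J\|_1/4\}.\tag{1.2}$$

Every even, translation-invariant, finite-range interaction belongs to $\mathcal B$ after multiplication by a small constant. To see this, attach each term to a connected set containing its support.

We consider the zero-field Gibbs measures on $\{-1,+1\}^{\mathbb Z^d}$, in the DLR sense, with formal weight

$$\exp\Big\{\beta\sum_{\{x,y\}}J(x-y)\sigma_x\sigma_y+\beta\sum_XV_X(\sigma)\Big\},\qquad\beta\ge0.\tag{1.3}$$

A measure is *periodic* if it is invariant under $q\mathbb Z^d$ for some $q\ge1$. Let $p(\beta,V)$ be the pressure. The spontaneous magnetization is

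$$m^*(\beta,V)=\max\{\mu(\sigma_0):\mu\text{ is a translation-invariant Gibbs measure}\}.$$

It equals the right derivative of the pressure with respect to a uniform field, at zero field. For a finite set $\Lambda$, write $S_\Lambda=\sum_{x\in\Lambda}\sigma_x$.

One example is the nearest-neighbor model on $\mathbb Z^3$ with the term

$$V_X=J_2(\sigma_1\sigma_3+\sigma_2\sigma_4)+J_4\,\sigma_1\sigma_2\sigma_3\sigma_4\tag{1.4}$$

on every unit square $X$, whose corners are numbered cyclically. Here $J_2$ and $J_4$ are small and of either sign. Another example is the axial next-nearest-neighbor (ANNNI) model with a weak competing coupling.

### 1.2 Previous results

**Ferromagnetic pair interactions.** Let $V=0$. Lebowitz [9] classified the translation-invariant Gibbs measures outside a countable set of temperatures. Bodineau [5] treated all $\beta>\beta_{\mathrm c}$ for finite-range $J$, and Raoufi [19] treated all $\beta$ and all irreducible summable $J$.

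Continuity of $m^*$ at $\beta_{\mathrm c}$ was proved for the nearest-neighbor model by Aizenman and Fernández [3] when $d\ge4$. Aizenman, Duminil-Copin and Sidoravicius [2] proved it for $d=3$ and for other reflection-positive interactions. Their proof combines random currents with the infrared bound. The extension to general finite-range ferromagnets appears among the open problems in [18, Section 6]. The recent scaling relations of [13] concern the unperturbed nearest-neighbor model on $\mathbb Z^3$.

**Perturbed models.** For $V$ of arbitrary sign, Dobrushin's theorem covers high temperatures and Pirogov–Sinai theory covers low temperatures. The critical results known to us are two-dimensional and expand around the exactly solvable model. Giuliani, Greenblatt and Mastropietro [8] obtained the scaling limit of energy correlations. The preprint [17] treats spin correlations for small square-symmetric finite-range even perturbations.

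**Lee–Yang theory.** The circle theorem [12] extends to certain many-body interactions by Asano contraction [4]; see [10]. Ruelle [21] characterized the Lee–Yang polynomials and showed that they form a set with nonempty interior. He had earlier used zero-free regions to prove uniqueness of the equilibrium state in a nonzero field [20]. These results do not determine the phases at zero field.

We know of no earlier result that determines the order of the transition for general weak perturbations such as (1.4) in $d=3$.

### 1.3 Contributions

For every $V\in\mathcal B$ and every $\beta$, we classify the periodic Gibbs measures and exclude latent heat (Theorem 1). For $d\ge3$, we prove that $m^*$ is continuous (Theorem 2) and bound the fluctuations of $S_\Lambda$ (Theorem 3). The classification follows from Theorem 4, which has no smallness assumption.

The main idea is as follows. Suppose that some phase has magnetization strictly between $-m^*$ and $m^*$. An arbitrarily weak even interaction can be chosen to favor that phase. It then creates a first-order transition at a nonzero field of the same order. But a weak even interaction preserves the Lee–Yang property, which forbids such a transition.

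Continuity needs a second ingredient. Two independent copies of the model form a four-state clock model. We show that its weight has nonnegative Fourier coefficients, even when $V$ is frustrated. Twisting one family of couplings then bounds the Dirichlet energy of the two-point function. This estimate takes the place of the infrared bound.

Section 2 states the results. Section 3 proves two estimates on finite graphs, and Section 4 deduces the theorems from them.

## 2 Main results

### 2.1 Phases and latent heat

**Theorem 1.** *Let $d\ge1$, $V\in\mathcal B$ and $\beta\ge0$.*

1. *Exactly one translation-invariant Gibbs measure $\mu^+$ satisfies $\mu^+(\sigma_0)=m^*(\beta,V)$. It is ergodic under $q\mathbb Z^d$ for every $q\ge1$.*
2. *Every periodic Gibbs measure is a convex combination of $\mu^+$ and its spin flip $\mu^-$. These two measures coincide if and only if $m^*(\beta,V)=0$.*
3. *The function $\beta\mapsto p(\beta,V)$ is continuously differentiable on $(0,\infty)$.*

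### 2.2 Continuity of the transition

**Theorem 2.** *Let $d\ge3$. The function $m^*$ is continuous on $[0,\infty)\times\mathcal B$, and $\mu^+$ is weakly continuous on the same set. For every $V\in\mathcal B$,*

$$\beta_{\mathrm c}(V):=\inf\{\beta:m^*(\beta,V)>0\}$$

*is positive and finite. At $\beta=\beta_{\mathrm c}(V)$ we have $m^*=0$, and there is exactly one periodic Gibbs measure.*

**Remark 1.** Some restriction on the dimension is necessary. For $d=1$, $V=0$ and $J(x)=|x|^{-2}$, the magnetization jumps [1].

**Remark 2.** We do not prove that $m^*$ is monotone in $\beta$. The last sentence of Theorem 2 holds at every boundary point of the set $\{\beta:m^*(\beta,V)>0\}$.

### 2.3 Fluctuations of the total spin

**Theorem 3.** *Let $d\ge3$. There is $C<\infty$, depending only on $J$ and $D$, such that for all $V\in\mathcal B$, all $\beta\ge\beta_0$ and all nonempty finite $\Lambda\subset\mathbb Z^d$,*

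$$\operatorname{Var}_{\mu^+}(S_\Lambda)\le C\beta^{-1/2}|\Lambda|^{3/2+1/d}.\tag{2.1}$$

*If in addition $m^*(\beta,V)=0$, then for all $t>0$,*

$$\mu^+\Big(|S_\Lambda|\ge t\,|\Lambda|^{3/4+1/(2d)}\Big)\le2\exp\Big\{-\frac{\beta^{1/2}t^2}{2C}\Big\}.\tag{2.2}$$

Both bounds apply at $\beta_{\mathrm c}(V)$. We do not expect the exponent in (2.1) to be optimal. What matters for Theorem 2 is that it is smaller than $2$.

### 2.4 General Lee–Yang systems

Let $\mathsf V$ be a finite set. To a weight $w:\{-1,+1\}^{\mathsf V}\to\mathbb C$ associate the polynomial

$$P_w(z)=\sum_\sigma w(\sigma)\prod_{x:\sigma_x=-1}z_x .$$

We call $w$ *stable* if $P_w(z)\ne0$ whenever all $|z_x|<1$. Taking $z_x=e^{-2h_x}$ shows that a stable weight satisfies

$$\sum_\sigma w(\sigma)e^{\sum_xh_x\sigma_x}\ne0\qquad\text{if }\operatorname{Re}h_x>0\text{ for all }x.\tag{2.3}$$

Let $\Phi=(\Phi_X)$ be any real, even, translation-invariant interaction with $\sum_{X\ni0}\|\Phi_X\|_\infty<\infty$. The formal weight is $\exp\sum_X\Phi_X$, so the temperature is included in $\Phi$.

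On $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$ define $W_L=\exp\sum_X\Phi_X$. The sum runs over sets of $\ell^\infty$-diameter less than $L/2$, taken modulo $L\mathbb Z^d$. Let $\mathbb E_L$ be expectation under the probability measure proportional to $W_L$. Let $\mathsf E_L$ be the set of adjacent pairs in $\mathbb T_L$.

**Theorem 4.** *Suppose that, for some $\kappa>0$ and all large $L$, the weight*

$$W_L(\sigma)\exp\Big\{-\kappa\sum_{\{x,y\}\in\mathsf E_L}\sigma_x\sigma_y\Big\}\tag{2.4}$$

*is stable. Then conclusions 1 and 2 of Theorem 1 hold for $\Phi$.*

**Remark 3.** Theorem 4 applies to any irreducible pair ferromagnet multiplied by the translates of a positive, even, stable local weight. That weight need not be close to a constant. For instance, it may equal $b\ge2$ when four given spins agree and $1$ otherwise [21, Example 7(d)].

## 3 Finite-graph estimates for perturbed ferromagnets

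In this section $(\mathsf V,\mathsf E)$ is a finite graph and $\kappa>0$ is arbitrary. Put

$$a=e^{-2\kappa},\qquad A=\frac{16}{(1-a)^2}.$$

For $\Lambda\subseteq\mathsf V$, let $\mathsf E(\Lambda)$ be the set of edges with both endpoints in $\Lambda$. We consider sums $U=\sum_XU_X$ over nonempty connected sets, where $U_X$ is a complex function of the spins in $X$. We write

$$\|U\|=\max_{x\in\mathsf V}\sum_{X\ni x}A^{|X|}\|U_X\|_\infty .$$

### 3.1 Stable weights

A weight on a subset of $\mathsf V$ may be viewed as a weight on $\mathsf V$. This multiplies its polynomial by factors $1+z_x$ and does not affect stability. The following facts are standard [4, 12, 21].

**Lemma 1.**

1. *For $K\ge0$, the weight $e^{K\sigma_x\sigma_y}$ is stable. Products of stable weights are stable.*
2. *If $\sum_Yc_Y\prod_{y\in Y}u_y$ has no zero with all $|u_y|<1$, then $|c_Y|\le|c_\varnothing|$ for every $Y$.*
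3. *Let $w$ be real and even, and let $x\in\mathsf V$. If $P_w|_{z_x=0}$ has no zero in the open unit polydisc, then $w$ is stable.*

*Proof.* Part 1 is Asano's form of the Lee–Yang theorem; see [21, Example 7(a) and Corollary A3].

For part 2, set $u_y=t$ on $Y$ and $u_y=0$ elsewhere. If $c_Y\ne0$, the resulting polynomial in $t$ has leading coefficient $c_Y$. The product of its roots has modulus $|c_\varnothing/c_Y|$, which is therefore at least $1$.

For part 3, put $B=P_w|_{z_x=0}$ and $B^\dagger(z)=B(1/z)\prod_{y\ne x}z_y$. Evenness gives $P_w=B+z_xB^\dagger$. For $0<t<1$, the polynomial $B_t(z)=B(tz)$ has no zero in the closed polydisc. Its coefficients are real, so $|(B_t)^\dagger|=|B_t|$ when all $|z_y|=1$. The maximum principle gives $|(B_t)^\dagger|\le|B_t|$ in the polydisc. Letting $t\uparrow1$, we obtain $|P_w|\ge(1-|z_x|)|B|>0$. ∎

### 3.2 Polymer representation

A *polymer* is a nonempty connected set $\gamma\subseteq\mathsf V$. Given functions $\rho_\gamma$ of the spins in $\gamma$, define

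$$\Xi_\Lambda=\sum_{\Gamma}\prod_{\gamma\in\Gamma}\rho_\gamma ,$$

where $\Gamma$ runs over collections of pairwise disjoint polymers in $\Lambda$. Thus $\Xi_\varnothing=1$, and for $x\in\Lambda$,

$$\Xi_\Lambda=\Xi_{\Lambda\setminus\{x\}}+\sum_{\gamma:\,x\in\gamma\subseteq\Lambda}\rho_\gamma\,\Xi_{\Lambda\setminus\gamma}.\tag{3.1}$$

The next lemma holds for spins with values in any finite set.

**Lemma 2.** *If $\|U\|\le1/2$, then $e^U=\Xi_{\mathsf V}$ for some functions $\rho_\gamma$ with*

$$\delta:=\max_x\sum_{\gamma\ni x}(A/2)^{|\gamma|}\|\rho_\gamma\|_\infty\le2\|U\|.\tag{3.2}$$

*If all $U_X$ are real, so are all $\rho_\gamma$. If all $U_X$ are invariant under a permutation of the spin values, so are all $\rho_\gamma$.*

*Proof.* Put $f_X=e^{U_X}-1$, so that $\|f_X\|_\infty\le2\|U_X\|_\infty$. Call a family of sets *linked* if its intersection graph is connected. Expand $\prod_X(1+f_X)$ and split each family into maximal linked subfamilies. This gives $e^U=\Xi_{\mathsf V}$, where $\rho_\gamma$ is the sum of $\prod_{X\in\mathcal X}f_X$ over linked families $\mathcal X$ with union $\gamma$. The last two assertions follow.

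Put $u_X=(A/2)^{|X|}\|f_X\|_\infty$. For a site $x$, sum $\prod_{X\in\mathcal X}u_X$ over linked families of at most $n$ sets whose union contains $x$. Let $t_n$ be the maximum of this sum over $x$, so $t_0=0$.

Remove from such a family one set $X$ containing $x$. The rest splits into linked families with disjoint unions, each meeting $X$. They can therefore be assigned to distinct sites of $X$. Hence

$$t_{n+1}\le\max_x\sum_{X\ni x}u_X(1+t_n)^{|X|}.$$

If $t_n\le1$, the right-hand side is at most $2\|U\|\le1$. So $t_n\le2\|U\|$ for all $n$. Since $|\gamma|\le\sum_{X\in\mathcal X}|X|$, this proves (3.2). ∎

### 3.3 Zero-free regions

The next proof adapts Dobrushin's induction for polymer models [6]. Once a site is no longer available to polymers, its ferromagnetic edges can be used to control ratios of partition functions.

**Proposition 5.** *The weight*

$$\exp\Big\{\kappa\sum_{\{x,y\}\in\mathsf E}\sigma_x\sigma_y+U(\sigma)+h\sum_x\sigma_x\Big\}$$

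*is stable in each of the following cases.*

- *(a) $h=0$, every $U_X$ is real and even, and $\|U\|\le1/4$.*
- *(b) $h>0$ and $\|U\|\le(1-e^{-2h})/4$. Here the $U_X$ may be complex and need not be even.*

*Proof.* Put $r=e^{-2h}$ and apply Lemma 2. Then $\delta\le1/2$, and in case (b) also $\delta\le(1-r)/2$.

For $\Lambda\subseteq\mathsf V$ and an edge set $F$ with $\mathsf E(\Lambda)\subseteq F\subseteq\mathsf E$, let

$$w_{\Lambda,F}=\Xi_\Lambda\exp\Big\{\kappa\sum_{\{x,y\}\in F}\sigma_x\sigma_y\Big\}.$$

Let $\Omega_\Lambda$ be the set of $z$ with $|z_y|<r$ for $y\in\Lambda$ and $|z_y|<1$ for $y\notin\Lambda$. Note that $\Omega_\Lambda\subseteq\Omega_{\Lambda'}$ when $\Lambda'\subseteq\Lambda$.

For $Q\subseteq\mathsf V$, let $z^Q$ be $z$ with the coordinates in $Q$ replaced by zero. This fixes the spins in $Q$ to $+1$. Suppressing $F$ and $z$, write

$$Z(\Lambda,Q)=P_{w_{\Lambda,F}}(z^Q).$$

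We prove the following by induction on $|\Lambda|$, for all admissible $F$, all $Q$ and all $z\in\Omega_\Lambda$:

$$Z(\Lambda,Q)\ne0,\tag{3.3}$$

$$|Z(\Lambda,Q)-Z(\Lambda\setminus\{x\},Q)|\le\delta\,|Z(\Lambda\setminus\{x\},Q\cup\{x\})|\qquad(x\in\Lambda).\tag{3.4}$$

The proposition is (3.3) with $\Lambda=\mathsf V$ and $Q=\varnothing$. For $\Lambda=\varnothing$, (3.3) follows from Lemma 1(1), and (3.4) is vacuous.

Now assume both statements for every proper subset $\Lambda'$ of $\Lambda$. Fix $F\supseteq\mathsf E(\Lambda)$ and $z\in\Omega_\Lambda$.

*Three consequences of the induction hypothesis.* First, let $g$ be a function of the spins in a set $\gamma$. Group the terms of $Z(\Lambda',Q)$ according to the set $Y$ of minus spins in $\gamma$, and call the resulting sums $c_Y$. Then $c_\varnothing=Z(\Lambda',Q\cup\gamma)$. By (3.3), Lemma 1(2) applies to these coefficients. Therefore

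$$|P_{g\,w_{\Lambda',F}}(z^Q)|\le2^{|\gamma|}\|g\|_\infty|Z(\Lambda',Q\cup\gamma)|.\tag{3.5}$$

Second, let $v\in Q\setminus\Lambda'$ and $\{v,y\}\in F$. The edge set $F\setminus\{\{v,y\}\}$ is still admissible for $\Lambda'$. Write its partition function as $c_0+c_1$, where $c_1$ collects the terms with $\sigma_y=-1$. As above, $|c_1|\le|c_0|$. Since $\sigma_v=+1$, restoring the edge gives

$$Z(\Lambda',Q)=e^\kappa(c_0+ac_1),\qquad Z(\Lambda',Q\cup\{y\})=e^\kappa c_0.$$

Hence

$$|Z(\Lambda',Q)|\ge(1-a)\,|Z(\Lambda',Q\cup\{y\})|.\tag{3.6}$$

Third, if $y\in Q\cap\Lambda'$, then (3.4) gives

$$|Z(\Lambda',Q)|\ge\tfrac12|Z(\Lambda'\setminus\{y\},Q)|.\tag{3.7}$$

*Proof of (3.4).* Let $\gamma\subseteq\Lambda$ be a polymer containing $x$. List its sites as $x=x_1,\dots,x_n$, so that each site after the first is adjacent to an earlier one. Put $\gamma_i=\{x_1,\dots,x_i\}$. All edges inside $\gamma$ belong to $F$. Applying (3.6) and then (3.7), with $\Lambda'=\Lambda\setminus\gamma_i$ and $y=x_{i+1}$, we get

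$$|Z(\Lambda\setminus\gamma_i,Q\cup\gamma_i)|\ge\frac{1-a}2\,|Z(\Lambda\setminus\gamma_{i+1},Q\cup\gamma_{i+1})|.$$

Together with (3.5), this yields

$$|P_{\rho_\gamma w_{\Lambda\setminus\gamma,F}}(z^Q)|\le\Big(\frac4{1-a}\Big)^{n}\|\rho_\gamma\|_\infty\,|Z(\Lambda\setminus\{x\},Q\cup\{x\})|.$$

We have $4/(1-a)\le A/2$. Summing over $\gamma$ and using (3.1) and (3.2) proves (3.4).

*Proof of (3.3).* Since $z^Q\in\Omega_\Lambda$, it suffices to treat $Q=\varnothing$. Fix $x\in\Lambda$.

In case (a), (3.4) with $Q=\{x\}$ shows that $Z(\Lambda,\{x\})\ne0$ throughout the open unit polydisc. The weight $w_{\Lambda,F}$ is real and even, so Lemma 1(3) gives (3.3).

In case (b), $Z(\Lambda\setminus\{x\},\varnothing)$ is affine in $z_x$ and has no zero for $|z_x|<1$. For $|z_x|<r$, its modulus is thus at least $(1-r)|Z(\Lambda\setminus\{x\},\{x\})|$. By (3.4),

$$|Z(\Lambda,\varnothing)|\ge(1-r-\delta)\,|Z(\Lambda\setminus\{x\},\{x\})|>0 .\qquad∎$$

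### 3.4 Positivity for two copies

For two configurations $\sigma,\sigma'$, set

$$\psi_x=\tfrac12(\sigma_x+\sigma_x')+\tfrac i2(\sigma_x-\sigma_x')\in\{1,i,-1,-i\}.$$

Then

$$2\operatorname{Re}(\bar\psi_x\psi_y)=\sigma_x\sigma_y+\sigma'_x\sigma'_y,\qquad 2\operatorname{Im}(\bar\psi_x\psi_y)=\sigma'_x\sigma_y-\sigma_x\sigma'_y.\tag{3.8}$$

The map $\psi\mapsto\bar\psi$ exchanges the two copies. The map $\psi\mapsto i\psi$ sends $(\sigma,\sigma')$ to $(\sigma',-\sigma)$.

Every function of $\psi$ has a unique expansion $f=\sum_n\hat f(n)\prod_x\psi_x^{n_x}$, with $n\in(\mathbb Z/4\mathbb Z)^{\mathsf V}$. We call $f$ *positive definite* if $\hat f\ge0$. We write $f\preceq g$ if $|\hat f|\le\hat g$. Products of positive definite functions are positive definite, and multiplication by such a function preserves $\preceq$. For $K\ge0$, expanding the exponential shows that $e^{2K\operatorname{Re}(\bar\psi_x\psi_y)}$ is positive definite.

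**Proposition 6.** *Suppose that every $U_X$ is real and even, and that $\|U\|\le1/8$. Let $w=\exp\{\kappa\sum_{\{x,y\}\in\mathsf E}\sigma_x\sigma_y+U\}$. Then $w(\sigma)w(\sigma')$ is a positive definite function of $\psi$.*

*Proof.* Apply Lemma 2 to $U(\sigma)+U(\sigma')$, with spins $\psi_x$. We obtain $\delta\le1/2$. Each $\rho_\gamma$ is real and invariant under both $\psi\mapsto\bar\psi$ and $\psi\mapsto i\psi$. For $\mathsf E(\Lambda)\subseteq F\subseteq\mathsf E$, put

$$E_F=\prod_{\{x,y\}\in F}e^{2\kappa(\operatorname{Re}(\bar\psi_x\psi_y)-1)},\qquad R_{\Lambda,F}=E_F\,\Xi_\Lambda.$$

The function $R_{\Lambda,F}$ is real and invariant under conjugation, so its Fourier coefficients are real.

We prove by induction on $|\Lambda|$ that $R_{\Lambda,F}$ is positive definite and that

$$R_{\Lambda,F}-R_{\Lambda\setminus\{x\},F}\preceq\tfrac12R_{\Lambda\setminus\{x\},F}\qquad(x\in\Lambda).\tag{3.9}$$

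The case $\Lambda=\varnothing$ is clear. Moreover, (3.9) implies $\hat R_{\Lambda,F}\ge\frac12\hat R_{\Lambda\setminus\{x\},F}\ge0$. So only (3.9) needs proof.

Let $\gamma\subseteq\Lambda$ be a polymer of size $k$ containing $x$, and let $T$ be a spanning tree of $\gamma$. As a function of $\zeta=\bar\psi_u\psi_v$, the factor of an edge $\{u,v\}$ takes the values $1,a,a^2,a$ at $\zeta=1,i,-1,-i$. Its Fourier coefficients are

$$\frac{(1+a)^2}4,\quad\frac{1-a^2}4,\quad\frac{(1-a)^2}4,\quad\frac{1-a^2}4.$$

The edge variables of $T$ are coordinates on the group $\{\pm1,\pm i\}^\gamma$ modulo constant rotations. Hence $\hat E_T(n)\ge((1-a)^2/4)^{k-1}$ for every $n$ supported in $\gamma$ with $\sum_yn_y=0$ modulo $4$.

By rotation invariance, the coefficients of $\rho_\gamma E_T$ vanish at all other $n$. Since $0<E_T\le1$, they are all bounded by $\|\rho_\gamma\|_\infty$. Therefore

$$\rho_\gamma E_T\preceq(A/4)^{k-1}\|\rho_\gamma\|_\infty E_T .$$

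Multiply by $R_{\Lambda\setminus\gamma,F\setminus T}$, which is positive definite by induction. Repeated use of (3.9) for smaller sets gives $R_{\Lambda\setminus\gamma,F}\preceq2^{k-1}R_{\Lambda\setminus\{x\},F}$. It follows that

$$\rho_\gamma R_{\Lambda\setminus\gamma,F}\preceq(A/2)^{k}\|\rho_\gamma\|_\infty R_{\Lambda\setminus\{x\},F}.$$

Summing over $\gamma$ and using (3.1) and (3.2) proves (3.9). Finally, by (3.8), $w(\sigma)w(\sigma')$ is a positive multiple of $R_{\mathsf V,\mathsf E}$. ∎

## 4 Proofs of the main theorems

We use four standard facts about translation-invariant, absolutely summable interactions [7, Chapters 4, 8 and 14–16]. Let $\mathcal G_q$ be the set of Gibbs measures invariant under $q\mathbb Z^d$. For a local function $f$ and a large multiple $L$ of $q$, let $\Sigma_Lf$ be the sum of the $(L/q)^d$ translates of $f$ by elements of $q\mathbb T_L$.

- **(G1)** The set $\mathcal G_q$ is nonempty, compact and convex. Its extreme points are ergodic under $q\mathbb Z^d$.
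- **(G2)** For real local $f$, the limit $p_q(f)=\lim_{L\to\infty}(L/q)^{-d}\log\mathbb E_Le^{\Sigma_Lf}$ exists. The tangent functionals to the pressure are the invariant Gibbs measures. In particular,
$$\lim_{t\downarrow0}\frac{p_q(tf)}t=H(f):=\max_{\mu\in\mathcal G_q}\mu(f).$$
- **(G3)** Weak limit points of the torus measures are Gibbs measures. If interactions converge in the norm $\sum_{X\ni0}\|\Phi_X\|_\infty$, then limit points of their Gibbs measures are Gibbs for the limit.
- **(G4)** The Gibbs measure is unique if $\sum_{X\ni0}(|X|-1)\|\Phi_X\|_\infty<1$ (Dobrushin's criterion).

### 4.1 General Lee–Yang systems

Assume the hypothesis of Theorem 4, and fix $q\ge1$. For an integer $r\ge1$, let $s_r$ be the average spin in $\{0,\dots,qr-1\}^d$, and put $s=s_1$. Then

$$\Sigma_Ls=q^{-d}S_{\mathbb T_L},\qquad \mu(s_r)=\mu(s)\quad(\mu\in\mathcal G_q).$$

Averaging $\mu$ over its translates shows that $H(s)=m^*$.

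The next lemma transfers the Lee–Yang property from partition functions to $H$.

**Lemma 3.** *Let $f$ be a real local function.*

1. *If $f$ is even, then $h\mapsto e^{H(f+hs)}$, $h>0$, extends holomorphically to $\{\operatorname{Re}h>0\}$. The extension has modulus at most $e^{\|f\|_\infty+|h|}$.*
2. *For any $f$, the function $\lambda\mapsto H(s+\lambda f)$ is real analytic near $0$.*

*Proof.* Attach $f$ to a connected set containing its support, and use the norm of Section 3 on the graph $(\mathbb T_L,\mathsf E_L)$. Then $\|\Sigma_Lf\|\le C_f$, with $C_f>0$ independent of $L$.

For part 1, let $0<t\le1/(4C_f)$. By Proposition 5(a), the weight $\exp\{\kappa\sum_{\mathsf E_L}\sigma_x\sigma_y+t\Sigma_Lf\}$ is stable. Its product with (2.4) is $W_Le^{t\Sigma_Lf}$, which is therefore stable. By (2.3),

$$M_{t,L}(h):=\mathbb E_L\exp\{t\Sigma_L(f+hs)\}\ne0\qquad(\operatorname{Re}h>0).$$

Take the holomorphic logarithm that is real for real $h$, and define

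$$\varphi_{t,L}(h)=\exp\Big\{\frac{\log M_{t,L}(h)}{t(L/q)^d}\Big\}.$$

Bounding the integrand of $M_{t,L}$ by its supremum gives $|\varphi_{t,L}(h)|\le e^{\|f\|_\infty+|h|}$, uniformly in $t$ and $L$. For real $h>0$, (G2) gives

$$\lim_{t\downarrow0}\lim_{L\to\infty}\varphi_{t,L}(h)=e^{H(f+hs)}.$$

Vitali's theorem, applied to each limit in turn, proves part 1.

For part 2, let $0<t\le1$ and put $h=tq^{-d}/2$, so that $1-e^{-2h}\ge h$. Let $\lambda$ be complex, with $|\lambda|<\lambda_0:=q^{-d}/(8C_f)$. Then $\|t\lambda\Sigma_Lf\|\le h/4$. Proposition 5(b) and the stability of (2.4) show that $W_L\exp\{t\lambda\Sigma_Lf+hS_{\mathbb T_L}\}$ is stable. Applying (2.3) with a further uniform field $h$, we obtain

$$\mathbb E_L\exp\{t\Sigma_L(s+\lambda f)\}\ne0\qquad(|\lambda|<\lambda_0).$$

The radius $\lambda_0$ is independent of $t$ and $L$. The argument of part 1 now extends $e^{H(s+\lambda f)}$ holomorphically to this disc. It is positive for real $\lambda$, so its logarithm is real analytic. ∎

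*Proof of Theorem 4.*

*Step 1: the maximizer is unique.* Let $\mu\in\mathcal G_q$ satisfy $\mu(s)=m^*$. For every real local $f$ and every real $\lambda$,

$$H(s+\lambda f)\ge H(s)+\lambda\mu(f).$$

By Lemma 3(2), $\mu(f)$ equals the derivative of the left-hand side at $\lambda=0$. So $\mu$ is unique, and we call it $\mu^+$.

A unique maximizer of an affine function is an extreme point. By (G1), $\mu^+$ is ergodic under $q\mathbb Z^d$. Each translate of $\mu^+$ is also a maximizer in $\mathcal G_q$, so $\mu^+$ is translation invariant. It is thus the maximizer in $\mathcal G_1$, and does not depend on $q$.

By symmetry, $\mu^-$ is the only element of $\mathcal G_q$ with $\mu^-(s)=-m^*$. Hence $\mu^+=\mu^-$ exactly when $m^*=0$.

*Step 2: there is no intermediate phase.* Suppose that $\mu_0\in\mathcal G_q$ is ergodic and that $m_0:=\mu_0(s)$ satisfies $|m_0|<m^*$. After a spin flip we may assume $0\le m_0<m^*$. Define

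$$\phi(u)=-(|u|-m_0)_+-(|u|-m^*)_+\quad(|u|\le1),\qquad f_r=\phi(s_r).$$

Each $f_r$ is local and even, and $\|f_r\|_\infty\le2$.

The function $u\mapsto\phi(u)+hu$ attains its maximum at $m_0$ when $0<h\le1$, and at $m^*$ when $1\le h<2$. Its maximum value is

$$\ell(h)=hm_0+(m^*-m_0)(h-1)_+,\qquad 0<h<2.$$

For every $\mu\in\mathcal G_q$,

$$\mu(f_r+hs)=\mu\big(\phi(s_r)+hs_r\big)\le\ell(h).$$

By the ergodic theorem, $s_r\to m_0$ in probability under $\mu_0$, and $s_r\to m^*$ in probability under $\mu^+$. Using these two measures for the lower bound, we obtain

$$\lim_{r\to\infty}H(f_r+hs)=\ell(h),\qquad0<h<2.$$

By Lemma 3(1), the functions $e^{H(f_r+hs)}$ have holomorphic extensions to the right half-plane, bounded by $e^{2+|h|}$ uniformly in $r$. Vitali's theorem shows that $e^{\ell}$ is analytic on $(0,2)$. But $\ell$ is not differentiable at $h=1$, a contradiction.

Thus every extreme point $\mu$ of $\mathcal G_q$ has $\mu(s)=\pm m^*$, and equals $\mu^\pm$ by Step 1. The Krein–Milman theorem completes the proof. ∎

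### 4.2 Phases of the perturbed model

*Proof of Theorem 1.* Suppose first that $\beta\le\beta_0$. The sum in (G4) is at most $\beta(\|J\|_1+\|V\|)<1$. So the Gibbs measure is unique, $m^*=0$, and conclusions 1 and 2 follow from (G1).

Now let $\beta\ge\beta_0$ and put $k=\lfloor\beta/\beta_0\rfloor$. Then $\beta/k\le2\beta_0$ and $k\kappa\le\beta j/2$. For large $L$, the torus weight factors as

$$W_L=w^k\exp\Big\{\sum_{\{x,y\}}K_{xy}\sigma_x\sigma_y\Big\},\qquad w=\exp\Big\{\kappa\sum_{\{x,y\}\in\mathsf E_L}\sigma_x\sigma_y+\frac\beta k\sum_XV_X\Big\}.\tag{4.1}$$

Here $K_{xy}$ is the original pair coupling, reduced by $k\kappa$ on $\mathsf E_L$. Hence

$$K_{xy}\ge0\ \text{ for all pairs},\qquad K_{xy}\ge\beta j/2\ge\kappa\ \text{ on }\mathsf E_L.\tag{4.2}$$

By (1.1) and (1.2), the perturbation in $w$ has norm at most $2\beta_0\|V\|\le1/8$. Proposition 5(a) shows that $w$ is stable. By (4.1), (4.2) and Lemma 1(1), the weight (2.4) is stable. Theorem 4 gives conclusions 1 and 2.

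For every $\beta$, it follows that

$$\nu_{\beta,V}=\tfrac12(\mu^++\mu^-)$$

is the only Gibbs measure invariant under translations and the spin flip. By compactness and (G3), **the torus measures converge to $\nu_{\beta,V}$, and $\nu_{\beta,V}$ is weakly continuous in $(\beta,V)$.**

The pressure is convex in $\beta$. By (G2), its subgradients are the numbers $\mu(\mathfrak e)$ with $\mu\in\mathcal G_1$, where

$$\mathfrak e=\frac12\sum_xJ(x)\sigma_0\sigma_x+\sum_{X\ni0}\frac{V_X}{|X|}.$$

This function is continuous and even. All subgradients therefore equal $\nu_{\beta,V}(\mathfrak e)$, which is continuous in $\beta$. This proves conclusion 3. ∎

### 4.3 Fluctuations of the total spin

Let $V\in\mathcal B$ and $\beta\ge\beta_0$. Write $G(x)=\nu_{\beta,V}(\sigma_0\sigma_x)=\mu^+(\sigma_0\sigma_x)$.

Adding phases to the couplings of a positive definite weight cannot increase its partition function. This principle is familiar from Ginibre's work and from the theory of plane rotators [11, 15]. Proposition 6 makes it available for the model (1.3).

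**Lemma 4 (Dirichlet energy bound).** *For every $z\in D$,*

$$\sum_{x\in\mathbb Z^d}\big(G(x+2z)-G(x)\big)^2\le\frac4{\beta j}.\tag{4.3}$$

*Proof.* Take $L$ large. Put $K=\beta j/2$ and $Y=\sum_{x\in\mathbb T_L}\bar\psi_x\psi_{x+z}$. By (3.8), (4.1), (4.2) and Proposition 6,

$$W_L(\sigma)W_L(\sigma')=e^{2K\operatorname{Re}Y}R(\psi),$$

where $R$ is real and positive definite. For real $\theta$, define

$$\mathcal Z(\theta)=\sum_\psi R(\psi)\exp\{Ke^{i\theta}Y+Ke^{-i\theta}\bar Y\}.$$

Both $Y$ and $\bar Y$ are positive definite. Expanding the exponential therefore gives $\mathcal Z(\theta)=\sum_{n\in\mathbb Z}c_ne^{in\theta}$ with all $c_n\ge0$. So the real function $\mathcal Z$ is maximal at $0$.

Let $\langle\cdot\rangle$ denote expectation for two independent copies of the torus model. Then

$$0\ge\frac{\mathcal Z''(0)}{\mathcal Z(0)}=K^2\big\langle(2\operatorname{Im}Y)^2\big\rangle-2K\langle\operatorname{Re}Y\rangle .$$

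Since $|Y|\le L^d$, we get $\langle(2\operatorname{Im}Y)^2\rangle\le2L^d/K$.

By (3.8), $2\operatorname{Im}Y=\sum_x\sigma'_x(\sigma_{x+z}-\sigma_{x-z})$. Put $G_L(x)=\mathbb E_L[\sigma_0\sigma_x]$. Independence and translation invariance give

$$\begin{aligned}L^{-d}\big\langle(2\operatorname{Im}Y)^2\big\rangle&=\sum_{x\in\mathbb T_L}G_L(x)\big(2G_L(x)-G_L(x+2z)-G_L(x-2z)\big)\\&=\sum_{x\in\mathbb T_L}\big(G_L(x+2z)-G_L(x)\big)^2.\end{aligned}$$

The last sum is thus at most $2/K$. Since $G_L\to G$ pointwise, Fatou's lemma proves (4.3). ∎

*Proof of Theorem 3.* Constants in this proof depend only on $J$ and $D$. By Bochner's theorem, there is a finite positive measure $\xi$ on $(\mathbb R/2\pi\mathbb Z)^d$ with

$$\operatorname{Cov}_{\mu^+}(\sigma_0,\sigma_x)=G(x)-(m^*)^2=\int e^{ik\cdot x}\,\xi(dk).$$

For $z\in D$, Lemma 4 says that the measure $(e^{2ik\cdot z}-1)\xi(dk)$ has square-summable Fourier coefficients. It therefore has an $L^2$ density. As $D$ generates $\mathbb Z^d$, it follows that $\xi$ is absolutely continuous outside the finite set $\mathcal N=\{0,\pi\}^d$.

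Consider the average of $\sigma_{2x}$ over $x\in\{1,\dots,n\}^d$. By dominated convergence, its variance tends to $\xi(\mathcal N)$. Theorem 1 says that $\mu^+$ is ergodic under $2\mathbb Z^d$, so this limit is zero. Thus $\xi(dk)=g(k)\,dk$, where $dk$ is normalized Lebesgue measure.

Put $\varepsilon(k)=\sum_{z\in D}|e^{2ik\cdot z}-1|^2$. Every coordinate vector is a sum of elements of $D$, so $\varepsilon(k)\ge c\operatorname{dist}(k,\mathcal N)^2$. Parseval's identity and (4.3) give

$$\int\varepsilon\,g^2\,dk\le\frac{4|D|}{\beta j}.$$

Let $F(k)=\sum_{x\in\Lambda}e^{ik\cdot x}$. Then $|F|\le|\Lambda|$ and $\int|F|^2dk=|\Lambda|$. Split the next integral according to whether $\operatorname{dist}(k,\mathcal N)\le\eta:=|\Lambda|^{-1/d}$. Since $d\ge3$,

$$\int\frac{|F|^4}{\varepsilon}\,dk\le C|\Lambda|^4\eta^{d-2}+C|\Lambda|^3\eta^{-2}=2C|\Lambda|^{3+2/d}.$$

By the Cauchy–Schwarz inequality,

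$$\operatorname{Var}_{\mu^+}(S_\Lambda)=\int|F|^2g\,dk\le\Big(\int\varepsilon g^2\,dk\Big)^{1/2}\Big(\int\frac{|F|^4}\varepsilon\,dk\Big)^{1/2}.$$

This proves (2.1).

For (2.2) we use Newman's argument [16]. The weight $W_L$ is stable, by (4.1). Apply (2.3) with field $u$ on $\Lambda$ and a positive field tending to zero elsewhere. Hurwitz's theorem shows that $\mathbb E_Le^{uS_\Lambda}\ne0$ for $\operatorname{Re}u>0$.

This function of $u$ is even and of exponential type, and it equals $1$ at the origin. Its Hadamard product is therefore $\prod_n(1+u^2/\theta_n^2)$, with real $\theta_n$ and $\sum_n\theta_n^{-2}=\frac12\mathbb E_LS_\Lambda^2$. For real $u$, it follows that

$$\mathbb E_Le^{uS_\Lambda}\le\exp\{\tfrac12u^2\,\mathbb E_LS_\Lambda^2\}.$$

If $m^*=0$, the torus measures converge to $\mu^+$, so the same bound holds under $\mu^+$. Chernoff's inequality and (2.1) give (2.2). ∎

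### 4.4 Continuity of the transition

*Proof of Theorem 2.* Let $\Lambda_n=\{1,\dots,n\}^d$, and define

$$M_n(\beta,V)=n^{-2d}\,\nu_{\beta,V}(S_{\Lambda_n}^2).$$

Each $M_n$ is continuous, by Section 4.2. For $\beta\ge\beta_0$ and $V\in\mathcal B$, Theorem 3 gives

$$0\le M_n(\beta,V)-m^*(\beta,V)^2=n^{-2d}\operatorname{Var}_{\mu^+}(S_{\Lambda_n})\le C\beta_0^{-1/2}n^{-(d-2)/2}.$$

Thus $(m^*)^2$ is a uniform limit of continuous functions on $[\beta_0,\infty)\times\mathcal B$. It vanishes on $[0,\beta_0]\times\mathcal B$. Since $m^*\ge0$, the function $m^*$ is continuous on $[0,\infty)\times\mathcal B$.

Suppose that $(\beta_n,V_n)\to(\beta,V)$. By (G3), any limit point of the corresponding measures $\mu^+$ is a translation-invariant Gibbs measure at $(\beta,V)$. Its magnetization is $\lim_nm^*(\beta_n,V_n)=m^*(\beta,V)$. By Theorem 1 it equals $\mu^+$, which proves weak continuity.

Taking $\Lambda=\{0\}$ in (2.1) gives $1-(m^*)^2\le C\beta^{-1/2}$. So $m^*>0$ for large $\beta$, and $\beta_0\le\beta_{\mathrm c}(V)<\infty$. Finally, $m^*(\cdot,V)$ is continuous and vanishes below $\beta_{\mathrm c}(V)$, so it vanishes at $\beta_{\mathrm c}(V)$. Theorem 1 then gives uniqueness of the periodic Gibbs measure there. ∎
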